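\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\def\Q{\mathbb Q}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\A{\mathbb A}
\def\Qb{\overline{\mathbb Q}}
\def\cO{\mathcal O}\def\Oh{\widehat{\mathcal O}}
\def\cL{\mathcal L}\def\cS{\mathcal S}\def\cN{\mathcal N}
\def\cG{\mathcal G}\def\cW{\mathcal W}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fc{\mathfrak c}
\def\fd{\mathfrak d}\def\ff{\mathfrak f}\def\fg{\mathfrak g}
\def\fm{\mathfrak m}\def\fp{\mathfrak p}\def\fq{\mathfrak q}
\def\ft{\mathfrak t}\def\fP{\mathfrak P}\def\fQ{\mathfrak Q}
\def\one{\mathbf 1}\def\N{\mathrm N}\def\bchi{\boldsymbol\chi}
\def\ord{\operatorname{ord}}\def\tors{\mathrm{tors}}
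\newcommand{\gen}[1]{\langle #1\rangle}

\title[Divisibility properties of Eisenstein--Kronecker cocycles]
{Divisibility properties of Eisenstein--Kronecker cocycles and trivial zeros of $p$-adic Hecke $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the normalized critical values of Hecke $L$-functions of a totally imaginary field are divisible by a product of local Tamagawa ideals. This holds at every prime $p$ and sharpens the integrality theorems of Fl\'orez and of Kings--Sprang. It follows that the rank zero Birch--Swinnerton-Dyer quotient of an elliptic curve with multiplication by $\cO_K$, over any number field containing $K$, is an integer, up to an explicit factor coming from wild ramification at non-split primes above $2$ and $3$. At ordinary primes the interpolating measure has a similar divisibility. This proves the lower bound in the trivial zero conjecture for Katz's $p$-adic $L$-functions, with no Leopoldt hypothesis.
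\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Eisenstein--Kronecker cohomology classes give access to the critical values of Hecke $L$-functions of fields that are not CM. For an extension $F$ of an imaginary quadratic field $K$, Bergeron, Charollois and Garc\'ia \cite{BCG} expressed these values through an explicit cocycle. Fl\'orez \cite{Flo} proved that this cocycle is integral at primes $p>3$ that split in $K$. He deduced the integrality of the critical values and a $p$-adic measure interpolating them, extending the work of Colmez and Schneps \cite{CS}. For any field containing a CM field, Kings and Sprang \cite{KS} proved integrality away from the conductor, the discriminant and the smoothing ideal, and constructed the measure at ordinary primes, generalizing Katz \cite{Ka}. In \cite{KS2} they also construct $p$-adic $L$-functions at unramified non-ordinary primes.

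Two conjectures predict more than integrality. The conjecture of Birch and Swinnerton-Dyer, and that of Bloch and Kato, say that a critical value acquires a Tamagawa factor for every prime dividing the conductor. For twists of particular CM elliptic curves, such bounds go back to Zhao \cite{Zh}; see also \cite{Ke}. Burungale and Flach \cite{BF}, following Rubin, proved the exact formula in analytic rank zero when $F(E_\tors)/K$ is abelian. Their proof rests on elliptic units and so needs this hypothesis.

The trivial zero conjecture says that Katz's $p$-adic $L$-function of a nontrivial character of finite order has, at $s=0$, one zero for each vanishing Euler factor. This point lies outside the range of interpolation. B\"uy\"ukboduk and Sakamoto \cite{BS} proved a leading term formula for imaginary quadratic fields, and a conditional one in general. For CM fields, Betina and Hsieh \cite{BH} assume Leopoldt hypotheses and some conditions on $p$. They obtain the first zero and, for anticyclotomic characters, the first derivative and the expected lower bound in the anticyclotomic direction.

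In this article we strengthen both the integrality theorem and the interpolation theorem to divisibility theorems, for all fields containing a CM field, and apply them to these two conjectures. Our cocycle is a variant of the coherent class of \cite{KS}, taken in the limit over all isogenies so that $S$-units act on it. We evaluate it with a theta form, in the spirit of \cite{Le,BCG,KS}. The divisibility comes from the cup product method that Spiess \cite{Sp} and Dasgupta--Spiess \cite{DS} developed for totally real fields; see also \cite{CD,BG}. The passage between infinity types follows ideas of Katz.

\subsection{Main results}\label{main}

Let $\Qb\subset\C$. Fix a prime $p$ and an embedding $\iota_p:\Qb\to\C_p$. Let $\Oh$ be the ring of integers of $\C_p$ and $R=\iota_p^{-1}(\Oh)$. We write $x\sim y$ if $x\in R^\times y$.

Let $F$ be a number field of degree $2n$, with integers $\cO$ and finite adeles $\A$, and let $\Sigma\subset\mathrm{Hom}(F,\C)$ be a CM type lifted from a CM subfield. For $\alpha,\beta\in\Z_{\ge0}^\Sigma$ put $x^\alpha=\prod\sigma(x)^{\alpha_\sigma}$, $\bar x^\beta=\prod\overline{\sigma(x)}^{\beta_\sigma}$, $\alpha!=\prod\alpha_\sigma!$ and $\one=(1,\dots,1)$. A \emph{critical character of type $(\alpha,\beta)$} is a locally constant homomorphism $\chi:\A^\times\to\Qb^\times$ whose restriction to $F^\times$ is
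\[
\lambda(x)=\bar x^{\beta}x^{-\alpha-\one}.
\]
It defines a character on ideals prime to its conductor, and $L(\chi,s)=\sum\chi(\fa)\N\fa^{-s}$. A subscript on $L$ indicates omitted Euler factors. The formulas
\[
\hat\chi(a)=\chi(a)\lambda(a_p)^{-1},\qquad \nu(a)=|a|\,N_{F/\Q}(a_p)
\]
define $\Oh^\times$-valued characters of $\mathrm{Gal}(F^{\mathrm{ab}}/F)$; uniformizers correspond to arithmetic Frobenius elements. For a fractional ideal $\fa$, we let $\gen\fa\in F^\times$ be a generator of $\fa$ at all primes above $p$.

A complex period $\Omega_{\alpha,\beta}$ is defined in Section \ref{periods}. The setting of \cite{Flo} is $\Sigma=\mathrm{Hom}_K(F,\C)$, $\alpha=(l-1)\one$ and $\beta=k\one$. Under the hypotheses made there, $\alpha!/\Omega_{\alpha,\beta}\sim\Gamma(l)^n(2\pi i)^{nk}/\Omega_\infty^{nk}\Omega_\infty^{*nl}$.

If $\ff$ is divisible by the conductor of $\chi$, we collect the partial $L$-values in the group ring of the ray class group:
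\[
\Theta_\ff(\chi)=\sum_{(\fa,\ff)=1}\chi(\fa)\N\fa^{-s}[\fa]\,\Big|_{s=0}\ \in\C[\mathrm{Cl}_\ff].
\]
Let $w(\chi)$ and $w^*(\chi)$ generate the ideals of $\Oh$ spanned by the values of $\hat\chi-1$ and of $\hat\chi-\nu$. For $v\nmid p$, let $t_v(\chi)$ generate the ideal spanned by the values of $\chi-1$ on $F_v^\times$.

\begin{mainthm}\label{A}
Let $p$ be any prime and $\chi$ a critical character of type $(\alpha,\beta)$.
\begin{enumerate}[(i)]
\item Let $\ff$ be divisible by the conductor of $\chi$ and by a prime $\fq\nmid p$, and let $\fc\nmid p\ff$ be a prime. Then, in $R[\mathrm{Cl}_\ff]$,
\[
\big(1-\chi(\fc)\N\fc\,[\fc]\big)\frac{\alpha!\,\gen\ff^{\alpha+\one}}{\Omega_{\alpha,\beta}}\,\Theta_\ff(\chi)
\ \in\prod_{v\mid\ff,\ v\nmid p\fq}\big(\chi(a)[a]-1:\ a\in F_v^\times\big).
\]
\item If $\ff$ is the conductor of $\chi$, then
\[
w(\chi)w^*(\chi)\,\frac{\alpha!\,\gen\ff^{\alpha+\one}}{\Omega_{\alpha,\beta}}\,L(\chi,0)\ \in\prod_{v\mid\ff,\ v\nmid p}t_v(\chi)\cdot\Oh .
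\]
\end{enumerate}
\end{mainthm}

The coefficients in (i) are normalizations of the values $L_{\ff,\fc}(\fa,\chi,0)$ of \cite{Flo}. Replacing the product by the unit ideal recovers the integrality of these values proved there, without the index $[U_\ff:V_\ff]$ and without conditions on the size, splitting or ramification of $p$. In (ii), $t_v(\chi)$ is the Tamagawa factor at $v$, and $w(\chi)$ and $w^*(\chi)$ are the two global torsion terms of the Bloch--Kato formula.

For elliptic curves we also treat the primes above $p$. Let $E/F$ be an elliptic curve with $\mathrm{End}_F(E)=\cO_K$, conductor $\ff^2=\prod\ff_v^2$ and Tamagawa numbers $c_v$. Let $\omega\ne0$ be an invariant differential and $\omega_v$ a N\'eron differential at $v$. Put
\[
\Omega_E=\frac{\prod_{v\nmid\infty}|\omega/\omega_v|_v}{\sqrt{|d_F|}}\prod_{v\mid\infty}\int_{E(F_v)}|\omega\wedge\bar\omega|,\qquad
\mathcal B(E/F)=\frac{L(E/F,1)\,|E(F)_\tors|^2}{\Omega_E\prod_vc_v}.
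\]
If $L(E/F,1)\neq0$, then $\mathcal B(E/F)$ is conjecturally the order of the Tate--Shafarevich group. It is a rational number by Deligne's conjecture for Hecke characters, proved by Kufner \cite{Ku}. Let $\cW$ be the set of primes $v$ with $v^2\mid\ff$ whose residue characteristic does not split in $K$. Every such $v$ divides $|\cO_K^\times|$.

\begin{mainthm}\label{B}
We have $\mathcal B(E/F)\prod_{v\in\cW}c_v\N\ff_v\in\Z$. In particular, $\mathcal B(E/F)$ always lies in $\Z[1/|\cO_K^\times|]$. It lies in $\Z$ if $2$ splits in $K$, or if $E$ has good or tame reduction at the primes dividing $|\cO_K^\times|$.
\end{mainthm}

We turn to interpolation. Let $\Sigma_p$ and $\overline\Sigma_p$ be the sets of primes induced by the embeddings $\iota_p\sigma$ and $\iota_p\bar\sigma$, for $\sigma\in\Sigma$. We call $\Sigma$ \emph{ordinary} if they are disjoint; in the setting of \cite{Flo} this means that $p$ splits in $K$. For $v\in\Sigma_p$ fix a uniformizer $\varpi$ and an additive character $\mathbf e_v$ of $F_v$ of conductor $\cO_v$. If $\chi$ has conductor exponent $c$ at $v$, put
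\[
\tau_v(\chi)=
\begin{cases}
1-\chi(v)^{-1}\N v^{-1},&c=0,\\
\N v^{-c}\sum_{y\in(\cO_v/\varpi^c)^\times}\chi(y\varpi^{-c})\,\mathbf e_v(y\varpi^{-c}),&c>0.
\end{cases}
\]
Let $S$ be a finite set of primes containing those above $p$. Let $\cG$ be the Galois group of the maximal abelian extension of $F$ unramified outside $S$, and let $\Lambda=\varprojlim_{m,\Delta}(\Oh/p^m)[\Delta]$, with $\Delta$ running over its finite quotients, be the ring of $\Oh$-valued measures on $\cG$. Let $J_S\subset\Lambda$ be the closed ideal generated by the products
\[
\prod_{v\in S-\Sigma_p}([a_v]-1)\prod_{v\in\Sigma_p}([a_v]-\nu(a_v)),\qquad a_v\in F_v^\times.
\]

\begin{mainthm}\label{C}
Suppose that $\Sigma$ is ordinary. There are $p$-adic periods $\eta,\eta'\in(\Oh^\times)^\Sigma$ and a unique $\mu\in\Lambda$ such that
\begin{equation}\label{interp}
\eta^\alpha\eta'^\beta\int_\cG\hat\chi\,d\mu=\frac{\alpha!}{\Omega_{\alpha,\beta}}\prod_{v\in\Sigma_p}\tau_v(\chi)\cdot L_{S-\Sigma_p}(\chi,0)
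\end{equation}
for all $(\alpha,\beta)$ and all critical $\chi$ of that type unramified outside $S$. Moreover,
\begin{equation}\label{inJ}
([g]-1)([g']-\nu(g'))\,\mu\in J_S\qquad\text{for all }g,g'\in\cG.
\end{equation}
\end{mainthm}

Up to smoothing and normalization, $\mu$ is the measure of \cite{Ka,CS,KS,Flo}. The new assertion is \eqref{inJ}. Let $\ell:\cG\to\Z_p^d$ be the maximal quotient of this form, and for a continuous character $\phi:\cG\to\Oh^\times$ put
\[
L_p(\phi;T)=\int_\cG\phi(g)\prod_{i=1}^d(1+T_i)^{\ell_i(g)}d\mu(g)\in\Oh[[T_1,\dots,T_d]].
\]

\begin{maincor}\label{D}
The order of vanishing of $L_p(\phi;T)$ at $T=0$ is at least
\[
\#\{v\in S-\Sigma_p:\phi=1\text{ on }F_v^\times\}+\#\{v\in\Sigma_p:\phi=\nu\text{ on }F_v^\times\}-\epsilon,
\]
where $\epsilon=1$ if $\phi\in\{1,\nu\}$ and $\epsilon=0$ otherwise.
\end{maincor}

Suppose that $F$ is a CM field. For a fixed infinity type, \eqref{interp} is the formula of Katz and Hida--Tilouine \cite{HT}, up to a constant and the choice of the $\mathbf e_v$. So the two measures differ by a constant and a group element. For $\phi$ of finite order, restriction to the cyclotomic line therefore gives, in the notation of \cite{BH},
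\[
\ord_{s=0}L_\Sigma(s,\phi)\ \ge\ r_\Sigma(\phi)=\#\{v\in\overline\Sigma_p:\phi(v)=1\}-\dim H^0(F,\phi).
\]

Two natural statements remain open here. Equality is predicted in \cite[Conjecture 1]{BH}, and we prove only this inequality; already for imaginary quadratic fields the other one amounts to the non-vanishing of an $\mathcal L$-invariant. Also, the factor over $\cW$ in Theorem \ref{B} should be unnecessary, and we have not been able to remove it.

\subsection{Outline of the paper}
Section \ref{cocycle} constructs the cocycle and relates it to $L$-values. Section \ref{arith} finds test functions on which it is integral and proves congruences between infinity types. Section \ref{divis} contains the cup product argument and the proof of Theorem \ref{A}. Theorem \ref{B} is proved in Section \ref{ell}, and Theorem \ref{C} and its corollary in Section \ref{meas}.

\section{The Eisenstein--Kronecker cocycle}\label{cocycle}

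After fixing periods, we define the cocycle over $R$ by means of local cohomology. We then compute its values over $\C$.

\subsection{Complex periods}\label{periods}
For a fractional ideal $\fa$, the torus $\C^\Sigma/\fa$ is a CM abelian variety. It has potentially good reduction \cite{ST}, so it comes from an abelian scheme $A_\fa$ over $R$. Homomorphisms and torsion points extend over $R$. The universal vector extension
\[
0\to W_\fa\to A^\natural_\fa\to A_\fa\to0
\]
has complex points $(F\otimes\C)/\fa$. We use coordinates $(z,w)\in\C^\Sigma\times\C^\Sigma$ in which $x\in F$ is $(x,\bar x)$ and the projection to $A_\fa$ is $z$.

Choose $\Omega,\Omega_\sigma,\Omega'_\sigma\in\C^\times$ so that, for $\fa=\cO$ and $a=1$,
\begin{equation}\label{prim}
a^{-\one}\Omega\bigwedge_\sigma dz_\sigma,\qquad
\sigma(a)\,\Omega_\sigma^{-1}\frac{\partial}{\partial z_\sigma},\qquad
\overline{\sigma(a)}^{\,-1}\Omega'_\sigma w_\sigma
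\end{equation}
are respectively an invariant $n$-form on $A_\fa$, an invariant vector field on $A^\natural_\fa$ and a linear form on $W_\fa$, each defined over $R$ and nonzero over its residue field. This is possible because each spans an eigenline for $\cO$. The same then holds for every $\fa$ with $a=\gen\fa$, since $a$ is a prime-to-$p$ quasi-isogeny $A_\cO\to A_\fa$. We set
\[
\Omega_{\alpha,\beta}=\Omega\prod_\sigma\Omega_\sigma^{\alpha_\sigma}(\Omega'_\sigma)^{-\beta_\sigma}.
\]

\subsection{The smoothed cocycle}
Fix an integral ideal $\fd$ prime to $p$ such that $1$ is the only root of unity congruent to $1$ modulo $\fd$. In particular $\fd\neq\cO$. Fix also a prime $\fc\nmid p\fd$. Put
\[
G=\{\gamma\in F^\times:\gamma\equiv1\ \mathrm{mod}^*\,\fd,\ \ord_\fc\gamma=0\},\qquad\Gamma=G\cap\cO^\times\simeq\Z^{n-1}.
\]
A \emph{level} is a pair $\fa\subset\fb$ of fractional ideals prime to $\fc\fd$. Choose $x_0\in\fb$ congruent to $1$ modulo $\fd$. Let $A=A_{\fa\fc\fd}$, and let $Z\subset A$ be the preimage of the section $-x_0$ of $A_{\fb\fd}$. This section is nonzero and has order prime to $p$, so $Z$ does not meet the zero section.

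Let $\cN$ be the direct image on $A$ of the structure sheaf of $A^\natural$. The group $\fa\fd/\fa\fc\fd=\cO/\fc$ has order prime to $p$, so it lifts uniquely to $A^\natural(R)$. It acts by translations preserving $Z$. Consider the idempotent $\varepsilon=1-\N\fc^{-1}\sum_{x\in\cO/\fc}x^*$.

\begin{lem}\label{vanish}
The complex $\varepsilon R\Gamma(A-Z,\cN)$ has cohomology only in degree $n-1$. The boundary map identifies this cohomology with $\varepsilon H^n_Z(A,\cN)$, which is flat over $R$.
\end{lem}

\begin{proof}
Pull back \'etale coordinates centred at the section $-x_0$. On an affine neighbourhood, $Z$ becomes the fibre over $0$ of a flat map to affine $n$-space over $R$. By flat base change, $H^i_Z(A,\cN)$ vanishes for $i\ne n$ and is flat over $R$ for $i=n$. The filtration of $\cN$ by degree in $w$ has graded pieces $\mathrm{Sym}^jW^\vee\otimes\cO_A$, and translations act trivially on $H^*(A,\cO_A)$. Hence $\varepsilon H^*(A,\cN)=0$, and the localization sequence gives the result.
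\end{proof}

The levels form a directed system as $\fa$ shrinks and $\fb$ grows. Let
\[
M=\varinjlim\varepsilon H^n_Z(A,\cN),
\]
a flat $R$-module. An element $\gamma\in G$ carries the level $(\fa,\fb)$ isomorphically to $(\gamma\fa,\gamma\fb)$, commutes with $\varepsilon$ and preserves the origin. If cohomology is computed by Godement resolutions, $\varinjlim\varepsilon R\Gamma(A-Z,\cN)$ is thus a complex of $R[G]$-modules, with cohomology $M$ in degree $n-1$ only. Evaluation at the origin of $A^\natural$ gives a morphism $M\to R[n-1]$ in the derived category of $R[G]$-modules. As $M$ is flat, we obtain maps
\[
\kappa:H_{n-1}(G,M\otimes_RB)\longrightarrow B,
\]
natural in the $R$-module $B$. We use the same letter for subgroups of $G$.

\subsection{Test functions}
Let $\A'$ be the ring of finite adeles away from $\fc\fd$. We write $\cS(X,B)$ for the locally constant, compactly supported functions $X\to B$. For $\varphi\in\cS(\A',\Qb)$ define a function on $\A$ by
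\[
\varphi^\sharp=\varphi\otimes1_{1+\fd\cO_\fd}\otimes(1_{\cO_\fc}-\N\fc\cdot1_{\fc\cO_\fc}).
\]
At a deep enough level, $\varphi^\sharp|_F$ is periodic under $\fa\fc\fd$ and is supported on those $x$ with $-x\in Z(\C)$. Over $\C$, local cohomology at a point is the space of polar parts. So we may put
\[
[\varphi]=[\varphi]_{\alpha,\beta}=\frac{\alpha!}{\Omega_{\alpha,\beta}}\sum_{x\in F/\fa\fc\fd}\varphi^\sharp(x)\left[\frac{(w+\bar x)^\beta}{(z+x)^{\alpha+\one}}\right]\in M\otimes_R\C.
\]
This class is fixed by $\varepsilon$ because the factor at $\fc$ has mean zero, and it does not depend on the level. The map $\varphi\mapsto[\varphi]$ is $G$-equivariant for the action $(\gamma\varphi)(x)=\lambda(\gamma)^{-1}\varphi(\gamma^{-1}x)$.

\begin{prop}\label{value}
For a suitable generator $[\Gamma]$ of $H_{n-1}(\Gamma,\Z)$ and every $\Gamma$-invariant $\varphi$,
\[
\kappa([\Gamma]\otimes[\varphi])=\frac{\alpha!}{\Omega_{\alpha,\beta}}\sum_{x\in F^\times/\Gamma}\varphi^\sharp(x)\lambda(x)N_{F/\Q}(x)^{-s}\Big|_{s=0}.
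\]
\end{prop}

\begin{proof}
Fix a level for $\varphi$ and let $U=(A-Z)(\C)$. Let $\mathcal A$ be the Dolbeault complex of $(0,*)$-forms on $U$ whose coefficients are polynomials in $w$. The natural map $R\Gamma(A-Z,\cN)\to\mathcal A$ respects $\Gamma$, $\varepsilon$, the boundary maps and evaluation at the origin. The vanishing statements used in Lemma \ref{vanish} also hold analytically. Thus $\varepsilon\mathcal A$ has cohomology only in degree $n-1$, where a class is determined by its boundary.

The group $\Gamma$ acts on $\mathbb R_{>0}^\Sigma$ by $t_\sigma\mapsto|\sigma(\gamma)|^{-2}t_\sigma$. It acts freely and cocompactly on $Y=\{\prod t_\sigma=1\}$. By the Poincar\'e lemma we may replace $\mathcal A$ by the complex of forms in $dt$ and $d\bar z$ on $Y\times U$, with differential $D=d_t+\bar\partial$. Suppose that $g=\varepsilon g$ is a closed $\Gamma$-invariant $(n-1)$-form in this complex, whose restriction to $t=\one$ has boundary $\pm\Omega_{\alpha,\beta}[\varphi]$. Then
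\begin{equation}\label{gint}
\Omega_{\alpha,\beta}\,\kappa([\Gamma]\otimes[\varphi])=\pm\int_{Y/\Gamma}g|_{z=w=0}.
\end{equation}

To construct $g$, put $\xi_\sigma=t_\sigma\bar z_\sigma$ for $t\in\mathbb R_{>0}^\Sigma$, and
\[
\Psi=w^\beta(-\partial_z)^\alpha\Big(e^{-\sum\xi_\sigma z_\sigma}\bigwedge_\sigma D\xi_\sigma\Big),\qquad
\vartheta=\sum_{x\in F}\varphi^\sharp(x)\Psi(t,z+x,w+\bar x).
\]
The coefficient of $\bigwedge D\xi_\sigma$ is holomorphic in $(\xi,z,w)$, so $D\Psi=0$. Since $\gamma^*\Psi=\lambda(\gamma)\Psi$, the form $\vartheta$ is $\Gamma$-invariant, and clearly $\varepsilon\vartheta=\vartheta$.

Write $t=ry$ with $r>0$ and $y\in Y$. On $U$, the form $\vartheta$ decays exponentially as $r\to\infty$. As $r\to0$ it decays exponentially in $1/r$ on all of $A(\C)$, by Poisson summation, because $\varphi^\sharp$ has mean zero. Both estimates hold locally uniformly and for all derivatives. So the integral $g$ of $\vartheta$ over $r$ is closed. Near $z=-x$, it differs by a smooth form from the integral of the term indexed by $x$. For $y=\one$ the integral of $\Psi$ is $w^\beta(-\partial_z)^\alpha$ applied to
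\[
(n-1)!\,|z|^{-2n}\sum_j(-1)^{j-1}\bar z_j\bigwedge_{i\ne j}d\bar z_i .
\]
This is the Bochner--Martinelli form, which represents $\pm[1/z^\one]$ \cite[Ch.~5, \S1]{GH}. Hence $g$ has the required boundary.

Finally, for $\mathrm{Re}(s)$ large, unfolding gives
\[
\int_{\mathbb R_{>0}^\Sigma/\Gamma}\Big(\prod_\sigma t_\sigma\Big)^s\vartheta|_{z=w=0}
=\prod_\sigma\Gamma(\alpha_\sigma+1+s)\sum_{x\in F^\times/\Gamma}\frac{\varphi^\sharp(x)\lambda(x)}{N_{F/\Q}(x)^{s}}.
\]
The left side is entire, and at $s=0$ it is the integral in \eqref{gint}. The signs depend only on conventions, and we absorb them in $[\Gamma]$.
\end{proof}

\subsection{Parametrization of the Hecke $L$-function}\label{param}
Let $\chi$ be critical of type $(\alpha,\beta)$, let $\Delta$ be a quotient of a ray class group, and put $B=R[\Delta]$ and $\bchi(a)=\chi(a)[a]$. Assume that $\bchi$ is trivial on $\cO_\fc^\times\times(1+\fd\cO_\fd)$. Then
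\[
(a\varphi)(x)=\bchi(a)^{-1}\varphi(a^{-1}x)
\]
extends the action of $G$ on $\cS(\A',\Qb[\Delta])$ to $\A'^\times$. Let $\mathbb U=\prod_{v\nmid\fc\fd}\cO_v^\times$. For $\mathbb U$-invariant $\varphi$ define
\[
P(\varphi)=\sum_{a\in\A'^\times/G\mathbb U}\kappa([\Gamma]\otimes[a\varphi])\in\C[\Delta].
\]
The index set is $\mathrm{Cl}_\fd$, so its representatives can be taken trivial at any given finite set of primes.

As $a$ runs over this set and $x$ over $F^\times/\Gamma$, the idele $a^{-1}x$ runs once over $\A^\times$ modulo $\mathbb U\times\cO_\fc^\times\times(1+\fd\cO_\fd)$. Proposition \ref{value} therefore turns $P(\varphi)$ into the zeta integral of $\varphi^\sharp$. Let $\varphi=\bigotimes\varphi_v$, with $\varphi_v=1_{\cO_v}$ outside a finite set $T$. Then
\begin{equation}\label{zeta}
P(\varphi)=\frac{\alpha!}{\Omega_{\alpha,\beta}}\big(1-\bchi(\fc)\N\fc\big)L_{T,\fd}(\bchi,0)\prod_{v\in T}\zeta_v(\varphi_v).
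\end{equation}
Here $\zeta_v(\varphi_v)$ is the value at $s=0$ of $\int\varphi_v(y)\bchi(y)|y|_v^s\,d^\times y$, where $\cO_v^\times$ has volume $1$. It will be finite in every case that we use.

\section{Arithmetic properties of the test functions}\label{arith}

The cocycle is defined over $R$, so integrality is the question of when $[\varphi]$ lies in $M$. We give criteria that involve only the component of $\varphi$ at $p$, and then compare different types at ordinary primes.

\subsection{Integrality}
Let $F_p=F\otimes\Q_p$ and $\cO_p=\cO\otimes\Z_p$. A function $\varphi_p$ on $F_p$ is \emph{$(\alpha,\beta)$-integral} if $[\varphi^p\otimes\varphi_p]_{\alpha,\beta}\in M$ for every $R$-valued test function $\varphi^p$ away from $p\fc\fd$.

Let $v\mid p$ and let $\fa\subset\fb$ be powers of $v$. A regular function $h$ on the finite flat $R$-scheme $\ker(A_\fa\to A_\fb)$ gives a function on $\fb\cO_v/\fa\cO_v$, which we extend by zero to $F_v$. We call the translates of $\gen\fb^\one h$ \emph{elementary}.

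\begin{prop}\label{integral}
\begin{enumerate}[(i)]
\item A product over $v\mid p$ of elementary functions is $(0,0)$-integral.
\item If $\fb\subset\cO$ and $x\in\cO_p$, then $\gen\fb^{\alpha+\one}1_{x+\fb\cO_p}$ is $(\alpha,\beta)$-integral.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $\fa\subset\fb$ be the products of the local ideals. Away from $p$, the function $\varphi^\sharp$ is an $R$-linear combination of characteristic functions of cosets of an ideal $\fm$ prime to $p$. By the Chinese remainder theorem, each coset contributes a function
\[
x\longmapsto\gen\fb^\one h(x-x_1)\quad\text{on }x_1+\fm\fb,
\]
where $x_1\in F$ and $h$ is regular on the kernel of $\pi:A_{\fm\fa}\to A_{\fm\fb}$. Indeed, this kernel is the product of the local ones. Let $X=\pi^{-1}(-x_1)$, which lies in $Z$ at a suitable level, and view $h$ as a function on $X$. It suffices to show that the contribution of the coset lies in $H^n_X(A_{\fm\fa},\cN)$.

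Let $t_1,\dots,t_n$ be \'etale coordinates on $A_{\fm\fb}$ centred at $-x_1$. By \eqref{prim} we have $\det(\partial t/\partial z)\sim\gen\fb^{-\one}\Omega$ at this point. So
\[
\delta=\frac{\gen\fb^\one}{\Omega}\left[\frac1{(z+x_1)^\one}\right]
\]
is a unit multiple of $[1/t_1\cdots t_n]$, and is defined over $R$. The class $\pi^*\delta$ is killed by the ideal of $X$, and the contribution is $h\,\pi^*\delta$.

(ii) We may assume that $\fb$ is supported at $p$. Take $\fa=\fb$ above; now $x_1$ is $p$-integral. Choose a fractional ideal $\fg\supset\fm\fb+x_1\cO$ prime to $p$. The map $A^\natural_{\fm\fa}\to A^\natural_\fg$ sends the preimage $X^\natural$ of $X$ into $W_\fg$, by $(-x,w)\mapsto(0,w+\bar x)$. Hence
\begin{equation}\label{u}
u_\sigma(-x,w)=\Omega'_\sigma\big(w_\sigma+\overline{\sigma(x)}\big)
\end{equation}
is a regular function on $X^\natural$. Put $D_\sigma=-\Omega_\sigma^{-1}\partial/\partial z_\sigma$. The contribution of the coset is $\gen\fb^\alpha D^\alpha(u^\beta\delta)$. It is defined over $R$ because the derivations $\sigma(\gen\fb)D_\sigma$ are.
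\end{proof}

Call a prime $v$ \emph{\'etale} if $v\notin\Sigma_p$, which includes every $v\nmid p$. Call it \emph{multiplicative} if $v\mid p$ and $v\notin\overline\Sigma_p$. For $v\mid p$ these names describe $A_\cO[v^\infty]$, whose dimension is the number of $\sigma\in\Sigma$ inducing $v$. For $f\in\cS(F_v,R)$ put
\[
\check f=f\quad(v\text{ \'etale}),\qquad
\check f(x)=\int_{F_v}f(y)\,\mathbf e_v(xy)\,dy\quad(v\text{ multiplicative}),
\]
where $\cO_v$ has volume $1$. Let $\cL_v$ be the $R$-module of all the $\check f$.

\begin{lem}\label{span}
If $v\mid p$ is \'etale or multiplicative, then $\cL_v$ is spanned by elementary functions.
\end{lem}

\begin{proof}
Let $\fb$ be a power of $v$. If $v$ is \'etale, then $\gen\fb^\one\sim1$ and we take $h$ constant. If $v$ is multiplicative, then $\gen\fb^\one\sim\N\fb$, and the transform of $1_{y+\fb^{-1}\cO_v}$ is $\N\fb\cdot\mathbf e_v(xy)1_{\fb\cO_v}(x)$. A character of the generic fibre of a finite flat commutative group scheme over $R$ is a regular function, since the corresponding point of the Cartier dual extends over $R$.
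\end{proof}

\subsection{$p$-adic periods and congruences}
Suppose that $\Sigma$ is ordinary. Then every prime is \'etale or multiplicative, so $\check f$ is defined for all $f\in\cS(F_p,R)$. It is $(0,0)$-integral by the last two results.

\begin{prop}\label{congruence}
There are $\eta,\eta'\in(\Oh^\times)^\Sigma$ with the following property. If $f\in\cS(F_p,R)$ is supported on $\cO_p$, then $\check f$ is $(\alpha,\beta)$-integral for all $(\alpha,\beta)$. If moreover $f_1\in\cS(F_p,R)$ satisfies $f_1(y)\equiv\eta^\alpha\eta'^\beta y^\alpha\bar y^\beta f(y)\bmod p^{m_0}$, then for $R$-valued $\varphi^p$
\[
[\varphi^p\otimes\check f]_{\alpha,\beta}\equiv[\varphi^p\otimes\check f_1]_{0,0}\pmod{p^{m_0}M}.
\]
\end{prop}

\begin{proof}
By linearity, let $f=1_{y+p^m\cO_p}$ with $m\ge\max(m_0,1)$. Write $p\cO=\fP\fQ$, with $\fP$ supported on $\Sigma_p$ and $\fQ$ on $\overline\Sigma_p$. We use the notation of the proof of Proposition \ref{integral}, with
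\[
\fa=\fQ^m,\qquad\fb=\fP^{-m}\fQ^m,\qquad h(x)=\prod_{v\in\Sigma_p}\mathbf e_v(xy_v),
\]
and with $x_1$ a $p$-integral element congruent to $y$ modulo $\fQ^m$. Take $\fg\supset\fm\fb+x_1\cO$ with $p$-part $\fP^{-m}$. By \eqref{prim}, the functions \eqref{u} are regular on $X^\natural$, and $D_\sigma$ is defined over $R$ on $A^\natural_{\fm\fa}$. The contribution of a coset is $D^\alpha(u^\beta h\,\pi^*\delta)$, which proves integrality. We now reduce its factors modulo $p^m$.

First, $u_\sigma$ is a homomorphism to $\mathbb G_a$ on the preimage in $A^\natural_{\fm\fa}$ of $H=\ker(A_{\fm\fa}\to A_\fg)$. By \eqref{prim} it is divisible by $p^m$ on $W_{\fm\fa}$, so over $R/p^m$ it descends to $H$. There it kills the multiplicative and the prime-to-$p$ parts. It thus factors through the constant group $\cO/\fQ^m$, on which it is $\cO$-linear via $\bar\sigma$. Hence on $X^\natural$ it is congruent to a constant of the form $\eta'_\sigma\,\bar\sigma(y)$. The functions \eqref{u} are compatible with the isogenies that change $\fm$, $\fg$ and $m$, so this defines a single element $\eta'_\sigma\in\Oh$.

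Over the residue field, $A^\natural_{\fm\fa}\to A^\natural_\fg$ factors through $A_{\fm\fa}$, since it is divisible by $p$. If $\eta'_\sigma$ were not a unit, the induced map from $A_{\fm\fa}$ to the push-out of $A^\natural_\fg$ along $\Omega'_\sigma w_\sigma$ would kill $H$. This would split the push-out along a nonzero linear form, contrary to universality.

Second, $\pi$ sends $D_\sigma$ to $p^m$ times an integral vector field, by \eqref{prim}. So $D_\sigma\pi^*\delta\equiv0$.

Third, over $R/p^m$ the completion of $A_{\fm\fa}$ along $X$ is a translate of the formal torus $A_\cO[\fP^\infty]$. The $\mathbf e_v$ identify its character group with $\cO_\fP=\prod_{v\in\Sigma_p}\cO_v$, and $h$ extends to the character given by $y$. So $D_\sigma h=l_\sigma(y)h$, where $l_\sigma$ is, up to sign, the image of $D_\sigma$ in
\[
\mathrm{Lie}(A_\cO)\otimes\Oh=\mathrm{Hom}_{\Z_p}(\cO_\fP,\Oh).
\]
This module is the $\cO_\fP$-component of $\mathrm{Lie}(A^\natural_\cO)\otimes\Oh$. Hence $l_\sigma$ is a primitive $\sigma$-eigenvector, that is, $l_\sigma=\eta_\sigma\sigma$ with $\eta_\sigma$ a unit.

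By the Leibniz rule, $D^\alpha(u^\beta h\,\pi^*\delta)\equiv\eta^\alpha\eta'^\beta y^\alpha\bar y^\beta\,h\,\pi^*\delta$. Summing over the cosets and applying $\varepsilon$ gives the congruence.
\end{proof}

\section{Divisibility properties of the cocycle}\label{divis}

We now use the action of the $S$-units to improve integrality to divisibility, by the method of \cite{Sp,DS}. The notation is that of Section \ref{param}.

\subsection{The local ideals}
For an \'etale or multiplicative prime $v\nmid\fc\fd$, define a character of $F_v^\times$ by
\[
\xi_v=\bchi|_{F_v^\times}\quad(v\text{ \'etale}),\qquad
\xi_v=\bchi^{-1}|\cdot|_v\quad(v\text{ multiplicative}).
\]
The action of $a\in F_v^\times$ on $\check f$ replaces $f(y)$ by $\xi_v(a)^{-1}f(a^{-1}y)$ in the first case, and by $\xi_v(a)f(ay)$ in the second. So the function
\[
\varphi_v^\circ=\check f,\qquad f=\xi_v^{-1}1_{\cO_v^\times},
\]
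is $\cO_v^\times$-invariant. If $v$ is \'etale, then $\zeta_v(\varphi^\circ_v)=1$. Let $v$ be multiplicative and $\Delta$ trivial. If $\chi$ is unramified at $v$, then $\varphi_v^\circ=1_{\cO_v}-\N v^{-1}1_{\varpi^{-1}\cO_v}$. Otherwise $\varphi_v^\circ$ is supported on $\varpi^{-c}\cO_v^\times$, where it is a Gauss sum. In both cases
\begin{equation}\label{tau}
\zeta_v(\varphi_v^\circ)=\tau_v(\chi)(1-\chi(v))^{-1},
\end{equation}
with $\chi(v)=0$ in the ramified case. Note that $\chi(v)\neq1$, as it is not a unit of $R$.

Assume now that $v\nmid p$ or that $\alpha=\beta=0$. Then for $a\in F_v^\times$
\begin{equation}\label{xi}
\xi_v(a)=\hat\chi(a)[a]\quad(v\text{ \'etale}),\qquad
\xi_v(a)^{-1}=\frac{\hat\chi(a)[a]}{\nu(a)}\quad(v\text{ multiplicative}).
\end{equation}
So $\xi_v$ has values in $B^\times$, and $\cL_v\otimes B$ is stable under $F_v^\times$. We let $I_v\subset B$ be the ideal generated by the values of $\xi_v-1$.

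\begin{prop}\label{cup}
Let $S$ be a finite set of such primes and $\cL_S=\bigotimes_{v\in S}\cL_v$. Let $\varphi^S$ be a $\mathbb U$-invariant test function away from $S$. Suppose that $[a\varphi^S\otimes f]\in M\otimes B$ for all $f\in\cL_S$ and all $a\in\A'^\times$ trivial at $p$ and at $S$. Then
\[
P\Big(\varphi^S\otimes\bigotimes_{v\in S}\varphi_v^\circ\Big)\in J:=\prod_{v\in S}I_v.
\]
\end{prop}

\begin{proof}
Choose uniformizers $\varpi_v$. Let $z_v\in H^1(F_v^\times,\cL_v\otimes B)$ be the class of the cocycle that vanishes on $\cO_v^\times$ and sends $\varpi_v$ to $\varphi_v^\circ$. Modulo $I_v$ the character $\xi_v$ is trivial, so
\[
\varphi_v^\circ\equiv(1-\varpi_v)\check f,
\]
with $f=1_{\cO_v}$ if $v$ is \'etale and $f=-1_{\varpi_v\cO_v}$ if $v$ is multiplicative. Moreover $\check f$ is $\cO_v^\times$-invariant modulo $I_v$. Hence $z_v$ vanishes modulo $I_v$, and it comes from $H^1(F_v^\times,\cL_v\otimes I_v)$.

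Let $r=|S|$, and let $\Gamma_S\simeq\Z^{n-1+r}$ be the group of $S$-units in $G$, with fundamental class $[\Gamma_S]$. The cup product $z\in H^r(\Gamma_S,\cL_S\otimes B)$ of the restrictions of the $z_v$ comes from $\cL_S\otimes J$. For $a$ as in the statement, $j_a(f)=[a\varphi^S\otimes f]$ is a $B[\Gamma_S]$-linear map $\cL_S\otimes B\to M\otimes B$. By the naturality of $\kappa$,
\begin{equation}\label{cap}
\kappa\big(j_a(z\cap[\Gamma_S])\big)\in J.
\end{equation}

We compute this cap product. Let $\Pi=\prod_{v\in S}\varpi_v^\Z$ and $\varphi_S^\circ=\bigotimes\varphi_v^\circ$. The valuations give a map $\Gamma_S\to\Pi$ with kernel $\Gamma$ and image $\Pi'$ of finite index, so $\Gamma_S\simeq\Gamma\times\Pi'$. The class $z$ is the image of a generator $z_0$ of $H^r(\Pi,\Z[\Pi])$ under this map and $b\mapsto b\varphi_S^\circ$. We have $z_0\cap[\Pi]=\pm1$, and Poincar\'e duality takes restriction to transfer. So $z_0|_{\Pi'}\cap[\Pi']=\pm\sum_{b\in\Pi/\Pi'}b$. By the K\"unneth formula,
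\[
z\cap[\Gamma_S]=\pm\sum_{b\in\Pi/\Pi'}[\Gamma]\otimes b\varphi_S^\circ.
\]
Let $a$ run over representatives of $\A'^\times/G\mathbb U\Pi$ that are trivial at $p$ and at $S$. Since $\Pi\cap G\mathbb U=\Pi'$, the products $ab$ represent $\A'^\times/G\mathbb U$. The sum of the elements \eqref{cap} is therefore $\pm P(\varphi^S\otimes\varphi_S^\circ)$.
\end{proof}

\subsection{Divisibility of the special values}

\begin{proof}[Proof of Theorem \ref{A}]
(i) The assertion for $\ff\fq^m$ projects to the assertion for $\ff$. So we may assume that the $\fq$-part of $\ff$ is a permissible ideal $\fd$. Take $\Delta=\mathrm{Cl}_\ff$ and $S=\{v\mid\ff:v\nmid p\fq\}$. For $v\notin S$, let $\varphi_v$ be $\bchi^{-1}1_{\cO_v^\times}$ if $v\mid\ff$ and $1_{\cO_v}$ otherwise. Put $\varphi^S=\gen\ff^{\alpha+\one}\bigotimes\varphi_v$. Its component at $p$ is a $B$-linear combination of the functions in Proposition \ref{integral}(ii), with $\fb=\ff$. Thus Proposition \ref{cup} applies. By \eqref{zeta}, the resulting element of $J$ is the one in the statement.

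(ii) The function $|\hat\chi-1|$ attains its maximum on an open set, and so does $|\hat\chi-\nu|$. By Chebotarev's theorem there are distinct primes $\fq$ and $\fc$, outside any given finite set, with
\begin{equation}\label{cheb}
(1-\chi(\fq))\Oh=w(\chi)\Oh,\qquad(1-\chi(\fc)\N\fc)\Oh=w^*(\chi)\Oh.
\end{equation}
Apply (i) to the modulus $\ff\fq$ and take the augmentation.
\end{proof}

\section{Elliptic curves with complex multiplication}\label{ell}

To prove Theorem \ref{B}, we compare the ideals $I_v$ with component groups, and the integral test functions with minimal discriminants.

Embed $K$ in $F$ by its action on $\mathrm{Lie}(E)$, fix $K\subset\C$, and let $\Sigma=\mathrm{Hom}_K(F,\C)$. Let $\fp$ be the prime of $K$ induced by $\iota_p$, so that $\Sigma_p=\{v\mid\fp\}$. By \cite[\S7]{ST} there is a character $\psi:\A^\times\to K^\times$ of conductor $\ff$, equal to $N_{F/K}$ on $F^\times$, such that an idele $a$ acts on $T_lE$ by $\psi(a)N_{F/K}(a_l)^{-1}$ for every prime $l$. Then $\chi=\psi^{-1}$ is critical of type $(0,0)$, the Galois group acts on $T_\fp E$ by $\hat\chi^{-1}$, and $L(E/F,1)=|L(\chi,0)|^2$ by Deuring's theorem. We take $\Delta$ trivial.

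\subsection{The local factors}
Let $\ft_v\subset\cO_K$ be the Fitting ideal of $\Phi_v=E(F_v)/E^0(F_v)$, so that $\N\ft_v=c_v$. Let $\pi\in\cO_K$ be a uniformizer at $\fp$. For $v\mid\fp$, let $f_v$ be the residue degree of $v$ over $\fp$ and $m_v$ the valuation of the minimal discriminant, and put $\delta_v=\pi^{f_vm_v/12}$.

\begin{lem}\label{local}
Let $v\mid\ff$.
\begin{enumerate}[(i)]
\item If $v\nmid\fp$, then $\Phi_v[\fp^\infty]\simeq E(F_v)[\fp^\infty]$ and $I_v=\ft_vR$.
\item If $v\mid\fp$ and $v^2\nmid\ff$, then $\ft_vR=R$ and $\delta_v\chi^{-1}1_{\cO_v^\times}$ is elementary.
\item If $v\mid\fp$, $v^2\mid\ff$ and $p$ splits in $K$, then $\delta_vI_v\subset\tau_v(\chi)\ft_vR$.
\end{enumerate}
\end{lem}

\begin{proof}
The reduction at $v$ is additive.

(i) The ring $\cO_K$ acts on the identity component $\mathbb G_a$ of the special fibre. As $\mathrm{End}(\mathbb G_a)$ is a domain of positive characteristic, the kernel of this action is a maximal ideal. Looking at the Lie algebra shows that it is $v\cap\cO_K$. So an element of $\fp$ prime to $v$ acts bijectively on $\mathbb G_a$ and on the formal group, hence on $E^0(F_v)$. This gives the isomorphism. The module $E(F_v)[\fp^\infty]$ is cyclic, and by \eqref{xi} its annihilator generates $I_v$.

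(ii) Let $k=\cO_K/\fp$, $q=|k|$ and $k_v=\cO/v$. The order $e$ of $\psi(\cO_v^\times)$ is prime to $p$, and so divides $q-1$. The curve has good reduction over a totally ramified extension $H/F_v$ of degree $e$. The N\'eron model of $\mathrm{Res}_{H/F_v}E$ then has connected special fibre, so the trace maps $E(H)$ into $E^0(F_v)$. Thus $e\Phi_v=0$ and $\ft_vR=R$.

Pass from a minimal equation to a good one over $H$ by $x=u^2x'+\cdots$, $y=u^3y'+\cdots$. Then $\ord_vu=m_v/12=j/(q-1)$ for an integer $j>0$. Let $g$ be an element of inertia corresponding to $a\in\cO_v^\times$. It acts on the good reduction by an automorphism $x'\mapsto(gu/u)^2x'+\cdots$, $y'\mapsto(gu/u)^3y'+\cdots$. This automorphism is $\psi(a)$, since the two agree on prime-to-$p$ torsion. Comparing their actions on the differential gives $\psi(a)\equiv u/gu$. By local class field theory, $g$ multiplies a $(|k_v|-1)$-th root of a uniformizer by a root of unity congruent to $a^{-1}$. Hence
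\begin{equation}\label{tame}
\psi(a)=\mathrm{Te}(N_{k_v/k}\,a)^j,
\end{equation}
where $\mathrm{Te}$ is the Teichm\"uller lift.

Let $E_0/R$ be the elliptic curve $\C/\fp$, so that $E_0[\fp](\C)=k$. Its formal group is a Lubin--Tate group for $K_\fp$. A formal parameter $t$ is therefore a regular function on $E_0[\fp]$ with $t(a)\equiv a\rho\bmod\rho^2$, where $\rho^{q-1}\sim\pi$. Lift a system of $k$-coordinates on $k_v$ to $\cO_K$-linear maps $l_1,\dots,l_{f_v}:\cO\to\cO_K$. They induce homomorphisms $\ker(A_v\to A_\cO)\to E_0[\fp]$. Let $Q$ be a form of degree $f_v$ over $\cO_K$ that lifts $N_{k_v/k}$ in these coordinates, and put $h_0=Q(t\circ l_1,\dots,t\circ l_{f_v})$. Then $h_0(x)/\rho^{f_v}$ lies in $R$ and reduces to $N_{k_v/k}\,x$. So the regular function
\[
h(x)=\sum_{a\in k_v^\times}\mathrm{Te}(N_{k_v/k}\,a)^{-1}h_0(ax)
\]
is a unit times $\rho^{f_v}\,\mathrm{Te}(N_{k_v/k}\,x)$. By \eqref{tame}, $h^j$ is a unit times $\delta_v\psi1_{\cO_v^\times}$.

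(iii) Here $p=2$, $\cO_K^\times=\{\pm1\}$, and $v$ is multiplicative. The values of $\xi_v$ lie in $\Z_2^\times$, so $I_v\subset2R$. We have $|\Phi_v|\le4$. By (i) applied to $\bar\fp$, the group $\Phi_v$ contains $E[\bar\fp]$, which has order $2$. So $2\in\ft_vR$, and it remains to prove that $\tau_v(\chi)$ divides $\delta_v$.

Let $c=\ord_v\ff$. Since $\chi(\varpi)\sim\N v^{-1}$, the number $\tau_v(\chi)$ is a unit times a quadratic Gauss sum. So $\tau_v(\chi)\sim\N v^{c/2}$, while $\delta_v\sim\N v^{m_v/12}$. There is a quadratic extension $H/F_v$ of conductor $v^c$ such that the corresponding twist $E'$ of $E$ has good reduction. This reduction is ordinary. Minimal equations of $E$ and $E'$ are related by a change of variables $(u,r,s,t)$ over $\cO_H$, with $\ord_vu=m_v/12$ and $ua_1'=a_1+2s$ \cite[III.1, VII.1.3]{Si}. The nontrivial automorphism $g$ of $H/F_v$ sends $u$ to $-u$, so $s-gs=ua_1'$. Now $a'_1$ is a unit by ordinarity, and the different of $H/F_v$ divides $s-gs$. Thus $m_v/12\ge c/2$.
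\end{proof}

\subsection{The Birch--Swinnerton-Dyer quotient}

\begin{proof}[Proof of Theorem \ref{B}]
We have $E(F)_\tors\simeq\cO_K/\mathfrak e$ for some ideal $\mathfrak e$. Then $w(\chi)$ generates $\mathfrak e\Oh$, and $w^*(\chi)$ generates $\bar{\mathfrak e}\Oh$ because $\chi(\fc)\N\fc=\overline{\psi(\fc)}$. Choose $\fd=\fq$ and $\fc$ as in \eqref{cheb}, prime to $p\ff$ and to the number of roots of unity of $F$. The product of the two smoothing factors is then a unit times $|E(F)_\tors|$.

Let $S$ consist of the primes in cases (i) and (iii) of Lemma \ref{local}. Define $\varphi^S$ by taking $\varphi_v=\delta_v\chi^{-1}1_{\cO_v^\times}$ in case (ii), $\varphi_v=\gen{\ff_v}^\one\chi^{-1}1_{\cO_v^\times}$ for $v\in\cW$ above $\fp$, and $\varphi_v=1_{\cO_v}$ for $v\nmid\ff$. By Proposition \ref{integral}(i) and Lemma \ref{span}, Proposition \ref{cup} applies. With \eqref{zeta}, \eqref{tau} and Lemma \ref{local}, it gives
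\begin{equation}\label{half}
|E(F)_\tors|\cdot\frac{L(\chi,0)}{\Omega}\prod_{v\mid\fp}\delta_v\cdot\prod_{v\in\cW}N_{F/K}\ff_v\ \subset\ \prod_{v\notin\cW}\ft_v\,R.
\end{equation}

It remains to compare periods. Choose $\omega$ minimal at all $v\mid p$. Write the period lattice of $(E,\omega)^\sigma$ as $\Omega_{E,\sigma}\fa_\sigma$, with $\fa_\sigma$ an ideal of $K$ prime to $p$. Let $b_1,\dots,b_n$ be a basis of $\cO\otimes\Z_{(p)}$ over $\cO_K\otimes\Z_{(p)}$, and put
\[
\mathsf d=\det(\sigma b_i),\qquad\mathsf X=L(\chi,0)\,\mathsf d\Big/\prod_\sigma\Omega_{E,\sigma}.
\]
Up to $\Z_{(p)}^\times$, we have $|d_F|^{1/2}=|d_K|^{n/2}|\mathsf d|^2$ and $\int|\omega\wedge\bar\omega|=|d_K|^{1/2}|\Omega_{E,\sigma}|^2$ at the place $\sigma$. Hence $L(E/F,1)/\Omega_E\in\mathsf X\overline{\mathsf X}\,\Z_{(p)}^\times$.

Let $\Omega_0\,dz$ generate the differentials of $\C/\cO_K$ over $R$. The $b_i$ define a prime-to-$p$ quasi-isogeny $(\C/\cO_K)^n\to A_\cO$, so $\Omega\sim\Omega_0^n/\mathsf d$. Each $E^\sigma$ is prime-to-$p$ isogenous to $\C/\cO_K$, so $(\Omega_0/\Omega_{E,\sigma})^{12}\sim\sigma(\mathrm{disc}(E,\omega))$. It follows that
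\[
\mathsf X\sim\frac{L(\chi,0)}{\Omega}\prod_{v\mid\fp}\delta_v.
\]
The number $\mathsf X$ does not depend on $\iota_p$. Apply \eqref{half} both to $\iota_p$ and to its composite with complex conjugation, and multiply. This gives $\mathcal B(E/F)\prod_{v\in\cW}c_v\N\ff_v\in R$. As $p$ and $\iota_p$ are arbitrary, this number is an algebraic integer. It is rational by \cite{Ku}.
\end{proof}

\section{$p$-adic measures and their trivial zeros}\label{meas}

Here $\Sigma$ is ordinary, and $S$, $\cG$ and $\Lambda$ are as in Section \ref{main}. We build a smoothed measure from the type $(0,0)$, prove that it interpolates all types, and then remove the smoothing.

\subsection{The smoothed measure}
For a unit $\gamma$, all conjugates of $\gamma^\one$ have absolute value $1$, so $\gamma^\one$ is a root of unity. It equals $1$ if $\gamma\equiv1\bmod p^2$. Hence there is a critical character $\chi_0$ of type $(0,0)$ unramified outside $p$. A measure on $\cG$ is determined by its integrals against the twists of $\hat\chi_0$ by characters of finite order.

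Let $\fc,\fd\notin S$ be distinct primes, with $\fd$ prime to the number of roots of unity of $F$. For a finite quotient $\Delta$ of $\cG$, take $\bchi=\chi_0[\,\cdot\,]$ and
\begin{equation}\label{phi}
\varphi=\bigotimes_{v\in S}\varphi^\circ_v\otimes\bigotimes_{v\notin S}1_{\cO_v}.
\end{equation}
By Proposition \ref{integral}(i), Lemma \ref{span} and Proposition \ref{cup}, the element $\theta_\Delta=P(\varphi)$ lies in $\prod_{v\in S}I_v\subset R[\Delta]$. These elements are compatible as $\Delta$ varies, and define $\theta\in\Lambda$. Let $\mu_{\fc,\fd}$ be the image of $\theta$ under the topological automorphism $[g]\mapsto\hat\chi_0(g)^{-1}[g]$ of $\Lambda$. By \eqref{xi},
\begin{equation}\label{smoothJ}
\mu_{\fc,\fd}\in J_S.
\end{equation}

\subsection{$p$-adic interpolation of special values}

\begin{prop}\label{smoothinterp}
The measure $\mu_{\fc,\fd}$ satisfies \eqref{interp} with the right side multiplied by $(1-\chi(\fd))(1-\chi(\fc)\N\fc)$.
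\end{prop}

\begin{proof}
Let $\varphi_\chi$ be the function \eqref{phi} formed with $\chi$ and the trivial group. By \eqref{zeta} and \eqref{tau}, we must show that $P(\varphi_\chi)=\eta^\alpha\eta'^\beta\int\hat\chi\,d\mu_{\fc,\fd}$.

Given $m$, choose $\Delta$ through which $\hat\chi\hat\chi_0^{-1}\bmod p^m$ factors. This character gives a ring homomorphism $\rho:R[\Delta]\to R/p^m$ with $\rho(\theta_\Delta)\equiv\int\hat\chi\,d\mu_{\fc,\fd}$. For an idele $y$ that is a unit at $p$,
\[
\rho(\chi_0(y)[y])\equiv\chi(y)\,y_p^\alpha\,\bar y_p^{-\beta}.
\]
Let $a$ be trivial at $S$. Away from $p$, the functions $\rho(a\varphi)$ and $a\varphi_\chi$ agree modulo $p^m$. At $p$ they are $\check f_1$ and $\check f$, where $f$ is supported on $\cO_p^\times$ and is given by $\chi$ at $\Sigma_p$ and by $\chi^{-1}$ at $\overline\Sigma_p$. The displayed formula shows that $f_1\equiv y^\alpha\bar y^\beta f$. By Proposition \ref{congruence},
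\[
[a\varphi_\chi]_{\alpha,\beta}=\eta^\alpha\eta'^\beta\rho\big([a\varphi]_{0,0}\big)\quad\text{in }M/p^mM.
\]
Apply $\kappa([\Gamma]\otimes\cdot)$ with coefficients in $R/p^m$, sum over $a$, and let $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Since $F$ is totally imaginary, $\cG$ has a quotient $\Z_p^2$. Let $g_1,g_2\in\cG$ map to a basis. We claim that $1-[g_1]$ is not a zero divisor, and that $1-[g_2]$ is not a zero divisor modulo $1-[g_1]$. Indeed, decompose $\Lambda$ as a product over the characters of the prime-to-$p$ part of $\cG$. Each factor has the form $\Lambda'[[T_1,T_2]]$, where $1+T_i$ is the $p$-part of $g_i$. In each factor, $1-[g_i]$ is either a unit or $-T_i$. After twisting, the claim also holds for the elements $1-\nu(g_i)^{-1}[g_i]$.

Put $x_\fd=1-[\fd]$ and $y_\fc=1-\N\fc\,[\fc]=1-\nu(\fc)^{-1}[\fc]$. By Proposition \ref{smoothinterp} and uniqueness,
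\begin{equation}\label{cross}
x_{\fd'}y_{\fc'}\,\mu_{\fc,\fd}=x_\fd y_\fc\,\mu_{\fc',\fd'}.
\end{equation}
Choose four distinct primes so that both $(\fd_1,\fd_2)$ and $(\fc_1,\fc_2)$ map to bases of $\Z_p^2$. By \eqref{cross} and the claim, $\mu_{\fc_i,\fd_1}=x_{\fd_1}\mu_i$ for some $\mu_i\in\Lambda$, and $y_{\fc_2}\mu_1=y_{\fc_1}\mu_2$. So $\mu_1=y_{\fc_1}\mu$ for some $\mu\in\Lambda$. Using \eqref{cross} once more, we get $\mu_{\fc,\fd}=x_\fd y_\fc\,\mu$ for all $\fc$ and $\fd$.

For a given $\chi$ we can choose $\fc$ and $\fd$ with nonzero smoothing factors, and \eqref{interp} follows. Finally, \eqref{smoothJ} is \eqref{inJ} for Frobenius elements $g$ and $g'$. These are dense and $J_S$ is closed.
\end{proof}

\subsection{The order of vanishing}

\begin{proof}[Proof of Corollary \ref{D}]
The map $[g]\mapsto\phi(g)\prod(1+T_i)^{\ell_i(g)}$ defines a continuous ring homomorphism $\Lambda\to\Oh[[T]]$ that sends $\mu$ to $L_p(\phi;T)$. Let $r$ be the total number of primes counted in the statement. For each of them, the corresponding factor of a generator of $J_S$ maps into the ideal $(T)$. So $J_S$ maps into the closed ideal $(T)^r$.

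If $\phi\ne1$, choose $g$ with $\phi(g)\ne1$; then the image of $[g]-1$ has order $0$. If $\phi=1$, choose $g$ with $\ell(g)\ne0$; then it has order $1$. Choose $g'$ in the same way, according to whether $\phi=\nu$. The image of $([g]-1)([g']-\nu(g'))$ has order $\epsilon$, and \eqref{inJ} shows that $L_p(\phi;T)$ has order at least $r-\epsilon$.
\end{proof}

\end{document}
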